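# The largest parameter space for adaptive confidence balls, and a prior that attains it

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the parameter spaces over which honest $\ell^2$-confidence sets of oracle diameter exist in the Gaussian sequence model. A bounded class that is invariant under rotations within dyadic blocks admits such sets if and only if, uniformly over the class and in $N$, the coefficients between $N$ and a fixed multiple of $N^2$ carry a fixed fraction of the energy beyond $N$. Bayesian inference attains this limit. We give one hierarchical Gaussian prior, free of the sample size and of tuning parameters, whose credible balls have oracle radius at every parameter and, inflated by a constant, are honest over every such class. No prior with independent blocks contracts at the oracle rate and has this coverage property.

## 1. Introduction

An adaptive estimator does not reveal how accurate it is. Confidence sets that are valid over a large nonparametric model can therefore shrink at the adaptive rate only to a limited extent ([10], [9], [1], [5], [14], [4]). For squared error loss they can adapt to smoothness in a range $[s,2s]$, and to go further some parameters must be excluded. The basic question is which ones.

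Several sufficient conditions are known: self-similarity ([13], [7], [3]), the polished tail condition of Szabó, van der Vaart and van Zanten [16] (extended in [15]), and Belitser's excessive bias restriction [2]. Nickl and Szabó [12] studied necessity within a family of self-similar subsets of Sobolev balls, indexed by a window exponent $\varepsilon$. They constructed confidence balls for $\varepsilon<s/(2s+1/2)$ and ruled them out for $\varepsilon>1/2$. A bound within one family does not identify the weakest condition, however. Their work also showed that the known guarantees for Bayesian credible sets ([16], [17]) stop short of what frequentist methods achieve. Whether Bayesian methods can reach the information theoretic limit was raised in [12] and in Nickl's discussion [11].

This article answers both questions for confidence sets of oracle diameter. We give a tail condition that is necessary and sufficient among all bounded classes defined through dyadic block energies. It is also necessary for individual sequences: if a sequence violates it, every adaptive confidence set fails at almost every block rotation of that sequence.

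Sufficiency is proved with the ordinary posterior of a single prior, in a non-asymptotic form. The prior links the variance at frequency $N$ to the variance at frequency $N^2$. We show that some dependence between blocks is unavoidable.

The oracle formulation, and the route to coverage through contraction and a posterior small ball bound, are taken from [2]. Gaussian block priors with random scales were used by Gao and Zhou [6] to obtain exact contraction rates; their scales are independent. Our lower bounds use Ingster's $\chi^2$ method [8], as do those in [1], [4] and [12].

## 2. Main results

We observe $Y=(y_k)$, where
$$y_k=f_k+g_k/\sqrt n,\qquad k\in\mathbb N,$$
with $f\in\ell^2$ and independent standard normal $g_k$. We write $\Pr_f$ and $E_f$ for probability and expectation, $\|\cdot\|$ for the $\ell^2$-norm, and $|C|$ for the diameter of a set $C$. The benchmark is the oracle projection risk
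$$R_n(f)=\min_{N\in\mathbb N}\Big(\frac Nn+\sum_{k\ge N}f_k^2\Big).$$

Confidence sets $C_n=C_n(Y)\subset\ell^2$ are assumed to have measurable graph and diameter. They are *honest* over $\Theta$ at level $1-\alpha$ if $\liminf_n\inf_{f\in\Theta}\Pr_f(f\in C_n)\ge1-\alpha$. They are *adaptive* if for every $\delta>0$ there is a $K$ with
$$\limsup_{n\to\infty}\ \sup_{f\in\ell^2}\ \Pr\nolimits_f\big(|C_n|^2>KR_n(f)\big)\le\delta. \tag{1}$$
If $\sum_k k^{2s}f_k^2\le B^2$, then $R_n(f)\le 2B^{2/(2s+1)}n^{-2s/(2s+1)}+1/n$. So (1) includes minimax adaptation to all Sobolev exponents and radii at once.

### 2.1. The tail condition

For $L\ge2$ define
$$\mathcal Q(L)=\Big\{f\in\ell^2:\ \sum_{k\ge N}f_k^2\le L\sum_{N\le k<LN^2}f_k^2\ \text{ for all }N\in\mathbb N\Big\},\qquad \mathcal Q=\bigcup_L\mathcal Q(L).$$
We say that the elements of $\mathcal Q$ have a *quadratically polished tail*. The square arises because the energy of $D$ coefficients can be estimated with precision $\sqrt D/n$. This is comparable with a squared radius $N/n$ when $D\asymp N^2$.

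The polished tail condition of [16] is the same inequality with the much shorter window $[N,\rho N]$. It is imposed only for $N\ge N_0$, but such a restriction can be absorbed into $L$. Hence polished tail classes lie in some $\mathcal Q(L)$.

The same holds for the self-similar classes of [12] with $\varepsilon\le1/2$. For these, once $2^J\in[N^2,2N^2)$ is large enough, the energy in $[2^{J(1-\varepsilon)},2^J]\subset[N,2N^2)$ is at least the energy beyond $2^J$. Unlike self-similarity, membership of $\mathcal Q$ requires no smoothness.

Let $I_l=\{2^l,\dots,2^{l+1}-1\}$, $l\ge0$, be the dyadic blocks. Let $\mathcal U$ be the compact group of operators that act as an orthogonal matrix on each block, and $dU$ its Haar probability measure. A class $\Theta$ is *invariant* if $U\Theta=\Theta$ for all $U\in\mathcal U$, that is, if membership depends only on the block energies. Rounding the window endpoints up to powers of two shows that $U\mathcal Q(L)\subset\mathcal Q(8L)$. In particular $\mathcal Q$ is invariant.

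**Theorem 1.** *Let $\Theta\subset\ell^2$ be bounded and invariant, and let $\alpha\in(0,1)$. The following are equivalent.*

(a) *There are adaptive confidence sets that are honest over $\Theta$ at level $1-\alpha$.*

(b) *$\Theta\subset\mathcal Q(L)$ for some $L$.*

(c) *For some constant $M$, the inflated credible balls $C_n(M)$ in (3) below are adaptive and honest over $\Theta$ at level $1-\alpha$.*

### 2.2. Construction of the credible ball

Put $\kappa=1/20$ and
$$a_l=\kappa2^{-l},\qquad a_{jl}=\kappa\,2^{-|l-2j|}\,1\{j\ge1,\ |l-2j|\le j/2\}.$$
Call $j$ a *parent* of $l$, and $l$ a *child* of $j$, if $a_{jl}>0$. In that case $3j/2\le l\le5j/2$. Level $j$ has at most $j+1$ children, and both $\sum_la_{jl}$ and $\sum_ja_{jl}$ are at most $3\kappa$.

Let $W_l$ and $W_{jl}$ be independent, with distribution functions $(1+t^{-2})^{-a_l}$ and $(1+t^{-2})^{-a_{jl}}$ on $(0,\infty)$. The prior $\Pi$ is the law of $\theta$ under
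$$v_l=\max\Big(W_l,\ \max_{j\text{ parent of }l}v_jW_{jl}\Big),\qquad \theta_k\mid v\ \overset{\text{ind.}}{\sim}\ N(0,2^{-l}v_l),\quad k\in I_l. \tag{2}$$
We have $EW_{jl}\le a_{jl}\int_0^\infty\log(1+t^{-2})\,dt=\pi a_{jl}$, and likewise $EW_l\le\pi a_l$. Since $3\pi\kappa<1/2$, it follows that $E\sum_lv_l<\infty$. Thus $\Pi$ is a probability measure on $\ell^2$.

Under (2), most blocks are negligible unless the data speak strongly for them. If block $j$ carries a clear signal, however, the blocks near $2j$ receive power law priors with exponents of order one. Moderate evidence then suffices to move their posterior, whatever the value of $n$.

Fix $\gamma\in(0,1)$. Choose a closed ball, with centre $\hat\theta_n$ and radius $\hat r_n$, that has posterior probability at least $1-\gamma$ and whose radius is at most twice the infimum over all such balls. A measurable choice is obtained by searching a countable dense family of balls. Set
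$$C_n(M)=\{\theta:\|\theta-\hat\theta_n\|\le M\hat r_n\}. \tag{3}$$

**Theorem 2.** *Let $\alpha,\delta\in(0,1)$ and $L\ge2$. There are constants $K=K(\alpha,\delta)$ and $c=c(\alpha,\delta,L)>0$ such that, for every $n\ge1$ and $f\in\ell^2$, the following statements hold simultaneously with $\Pr_f$-probability at least $1-\alpha$.*

(i) *$\Pi\big(\|\theta-f\|^2>KR_n(f)\mid Y\big)\le\delta$.*

(ii) *If $f\in\mathcal Q(L)$, then $\sup_{a\in\ell^2}\Pi\big(\|\theta-a\|^2\le cR_n(f)\mid Y\big)\le\delta$.*

**Corollary 1.** *For every $\alpha\in(0,1)$ and $L\ge2$ there are $K=K(\alpha,\gamma)$ and $M=M(\alpha,\gamma,L)$ such that, for all $n\ge1$,*
$$\sup_{f\in\ell^2}\Pr\nolimits_f\big(\hat r_n^2>KR_n(f)\big)\le\alpha,\qquad\inf_{f\in\mathcal Q(L)}\Pr\nolimits_f\big(f\in C_n(M)\big)\ge1-\alpha.$$

*Proof.* Apply Theorem 2 with $\delta<\min(\gamma,1-\gamma)$. By (i), the ball of squared radius $KR_n(f)$ around $f$ has posterior mass at least $1-\delta$. Hence $\hat r_n^2\le4KR_n(f)$, and this ball meets the credible ball. By (ii), $\hat r_n^2>cR_n(f)$ when $f\in\mathcal Q(L)$. Therefore $\|f-\hat\theta_n\|\le(1+\sqrt{K/c})\,\hat r_n$. ∎

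The coverage argument applies to every ball of posterior mass at least $1-\gamma$, including the one centred at the posterior mean.

### 2.3. Information theoretic lower bounds

**Theorem 3.** *Let $C_n$ be any adaptive confidence sets. For all $\alpha>0$, $B>0$ and $n_0\in\mathbb N$ there is an $L$ with the following property. For every $f\notin\mathcal Q(L)$ with $\|f\|\le B$ there is an $n\ge n_0$ such that*
$$\int\Pr\nolimits_{Uf}(Uf\in C_n)\,dU\le\alpha. \tag{4}$$
*In particular, if $f\notin\mathcal Q$, then $\liminf_n\Pr_{Uf}(Uf\in C_n)=0$ for almost every $U\in\mathcal U$.*

*Proof of Theorem 1.* Corollary 1 shows that (b) implies (c), and (c) contains (a). Under (a), coverage on $\Theta$ is at least $(1-\alpha)/2$ for all $n$ beyond some $n_0$. Apply Theorem 3 with this $n_0$, with $(1-\alpha)/4$ in place of $\alpha$, and with $B$ a bound for $\Theta$. By invariance no $f\in\Theta$ can satisfy (4), so $\Theta\subset\mathcal Q(L)$. ∎

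Every sequence thus falls into one of two cases. If $f\in\mathcal Q$, one inflated credible ball covers every rotation of $f$, at the prescribed level and for every $n$. If $f\notin\mathcal Q$, every adaptive procedure fails at almost every rotation of $f$.

The next result shows that the scales in (2) cannot be made independent. It applies in particular to priors with independent coordinates.

**Theorem 4.** *Let $\Pi_n$ be priors on $\ell^2$, possibly depending on $n$, under which the blocks $(\theta_k:k\in I_l)$ are independent. Suppose that for every $\delta>0$ there is a $K$ such that, for all large $n$,*
$$\sup_{f\in\ell^2}E_f\,\Pi_n\big(\|\theta-f\|^2>KR_n(f)\mid Y\big)\le\delta. \tag{5}$$
*Then, for every $\gamma$ and $M$, the sets (3) built from $\Pi_n$ satisfy*
$$\inf\big\{\Pr\nolimits_f(f\in C_n(M)):f\in\mathcal Q(12),\ \|f\|\le2\big\}\to0.$$

**Remark 1.** The inflation factor must depend on $L$. The unit ball of $\mathcal Q$ lies in no single $\mathcal Q(L)$, so by Theorem 1 no adaptive procedure is honest over it. Any sequence $M_n\to\infty$ gives coverage tending to one uniformly on each $\mathcal Q(L)$.

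**Remark 2.** As in [2], the diameter in (1) is controlled on all of $\ell^2$. Theorem 3 uses this only at finitely supported sequences. Some requirement outside $\Theta$ is needed for necessity, since a class consisting of one orbit would reveal its block energies in advance. Our coverage statements are inequalities; we do not claim the exact asymptotic level obtained in [12].

## 3. Proof of Theorem 2

Fix $n$ and $f$, and put
$$d_l=2^l,\qquad x_l=nv_l,\qquad \mu_l=n\sum_{k\in I_l}f_k^2,\qquad m_l=n\sum_{k\in I_l}y_k^2-d_l\ \ge-d_l .$$
Given $x_{<l}=(x_0,\dots,x_{l-1})$, the prior distribution function of $x_l$ is
$$F_l(t)=\Big(1+\frac{n^2}{t^2}\Big)^{-a_l}\prod_j\Big(1+\frac{x_j^2}{t^2}\Big)^{-a_{jl}}.$$
Thus $dF_l=F_lh_l\,dt/t$, where
$$h_l(t)=\frac{2a_ln^2}{n^2+t^2}+\sum_j\frac{2a_{jl}x_j^2}{x_j^2+t^2}. \tag{6}$$
The function $h_l$ is decreasing in $t$, and $2a_l/(1+t^2)\le h_l(t)\le1$.

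Integrating out $\theta$ shows that the posterior of $x$ has density proportional to $\prod_l\lambda_l(x_l)$ with respect to its prior, where
$$\lambda_l(t)=\Big(1+\frac t{d_l}\Big)^{-d_l/2}\exp\frac{(m_l+d_l)t}{2(d_l+t)},\qquad(\log\lambda_l)'(t)=\frac{d_l(m_l-t)}{2(d_l+t)^2}. \tag{7}$$
Write $m_l^\pm$ for the positive and negative parts of $m_l$. Integrating the derivative gives, for $0\le s\le t$,
$$-\frac{m_l^-t}{2d_l}-\frac{t^2}{4d_l}\ \le\ \log\frac{\lambda_l(t)}{\lambda_l(s)}\ \le\ \min\Big(\frac{m_l^+t}{2d_l},\frac{(m_l^+)^2}{4d_l}\Big). \tag{8}$$
Given $x$ and $Y$, the $\theta_k$, $k\in I_l$, $l\ge0$, are independent $N(w_ly_k,w_l/n)$, where $w_l=x_l/(d_l+x_l)$.

Let $J$ be the smallest even integer with $J\ge10$ and $r:=2^J\ge nR_n(f)$. Since $nR_n(f)\ge1$, and the minimising $N$ in $R_n(f)$ is at most $r$,
$$r\le2^{10}nR_n(f),\qquad\sum_{l>J}\mu_l\le r. \tag{9}$$
Call level $l$ *strong* if $\mu_l\ge K_1d_l$, where $K_1$ will be chosen below. Let $j^*$ be the largest strong level, with $j^*=0$ if there is none. Put
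$$\omega_l=\big(1+\min\{l,\ |l-2J|,\ |l-2j^*|\}\big)^{1/4}\le\sqrt{d_l}.$$
We work on the event $\mathcal E$ that
$$|m_l-\mu_l|\le\mu_l/4+\Lambda\omega_l\sqrt{d_l}\quad\text{and}\quad\sum_{k\in I_l}g_k^2\le\Lambda d_l\qquad\text{for all }l. \tag{10}$$

There is a $\Lambda=\Lambda(\alpha)\ge1$, not depending on $K_1$, for which $\Pr_f(\mathcal E)\ge1-\alpha$. To see this, note that
$$m_l-\mu_l=\sum_{k\in I_l}(g_k^2-1)+2\sqrt n\sum_{k\in I_l}f_kg_k$$
has eighth moment at most an absolute constant times $(d_l+\mu_l)^4$. Also $\sum_l\omega_l^{-8}$ is bounded by an absolute constant. Hence, outside an event of probability $O(t^{-8})$, for all $l$,
$$|m_l-\mu_l|\le t\omega_l\sqrt{d_l+\mu_l}\le\mu_l/4+(t+t^2)\omega_l\sqrt{d_l}.$$
The second part of (10) follows from Chebyshev's inequality and a union bound.

On $\mathcal E$, (8) shows that $\prod_l\lambda_l(x_l)$ converges for every summable $x$. Below, $c$ and $C$ denote positive constants that may change from line to line. They never depend on $n$, $f$, $l$ or $Y\in\mathcal E$.

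The proof rests on two lemmas, proved in Sections 3.1 and 3.2. The first prevents the posterior from overlooking a visible block. The second prevents it from adding too much energy at high levels.

**Lemma 1.** *On $\mathcal E$ the following hold with $C=C(\Lambda)$.*

a) *If $m_l>0$ and $t_l=\frac14\min(m_l,\sqrt{m_ld_l})$, then*
$$\Pi(x_l\le t_l\mid x_{<l},Y)\le C\,\frac{1+m_l/\sqrt{d_l}}{h_l(m_l)}\exp\Big\{-\frac1{36}\min\Big(\frac{m_l^2}{d_l},\sqrt{m_ld_l}\Big)\Big\}.$$

b) *$\Pi(x_0\le\eta\mid Y)\le C\eta^{2\kappa}$ for $0<\eta\le1/2$.*

**Lemma 2.** *There is a $C=C(\Lambda,\delta)$ such that $\Pi\big(\sum_{l>J}x_l>Cr\mid Y\big)\le\delta$ on $\mathcal E$.*

It suffices to prove the theorem with a fixed multiple of $\delta$ in place of $\delta$.

**Strong levels.** Take $K_1\ge4\Lambda$. At a strong level, (10) gives $\mu_l/2\le m_l\le3\mu_l/2$ and $m_l\ge d_l$. Therefore $h_l(m_l)\ge\kappa m_l^{-3}$, and Lemma 1a) yields
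$$\Pi(x_l\le t_l\mid Y)\le Cm_l^4e^{-\sqrt{m_l}/36}\le\frac C{m_l}\le\frac{2C}{K_1d_l}.$$
Fix $K_1=K_1(\Lambda,\delta)$ so large that these bounds sum to at most $\delta$. With posterior probability at least $1-\delta$, every strong level then has $x_l>\sqrt{m_ld_l}/4$, and consequently
$$x_l\ge d_l/4,\qquad(1-w_l)^2\mu_l\le32d_l. \tag{11}$$

**Proof of (i).** By (10),
$$n\int\|\theta-f\|^2\,d\Pi(\theta\mid x,Y)\le(1+2\Lambda)\sum_l\min(d_l,x_l)+2\sum_l(1-w_l)^2\mu_l .$$
On the event of Lemma 2, the first sum is at most $2r+Cr$. In the second sum, the levels $l>J$ contribute at most $r$, by (9). On (11), each level $l\le J$ contributes at most $\max(K_1,32)\,d_l$. The right side is therefore at most $Cr$ with posterior probability at least $1-2\delta$. Markov's inequality and (9) give (i).

**Proof of (ii).** Let $f\in\mathcal Q(L)$, $j=j^*$ and $q=\lceil\log_2L\rceil+1$. Constants may now depend on $\Lambda$, $\delta$ and $L$, but not on the constant $K_2$ introduced below until it has been fixed. Taking $N=2^{j+1}$ in the definitions of $R_n(f)$ and $\mathcal Q(L)$ gives
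$$nR_n(f)\le2^{j+1}+L\sum_{l=j+1}^{2j+q}\mu_l. \tag{12}$$
By (11) and Lemma 1b), there is an $\eta=\eta(\Lambda,\delta)>0$ such that $x_j\ge\eta2^j$ with posterior probability at least $1-\delta$.

Write the levels in the sum (12) as $l=2j+q-i$ with $i\ge0$. Call such a level *relevant* if $\mu_l\ge K_22^{j-i/4}$. The other levels contribute at most $CK_22^j$ to (12).

For a relevant level we have $\mu_l/\sqrt{d_l}\ge K_22^{i/4-q/2}$ and $\omega_l\le(1+q)^{1/4}2^{i/4}$. So for $K_2$ large, (10) gives
$$\mu_l/2\le m_l\le3\mu_l/2,\qquad z:=m_l/\sqrt{d_l}\ge K_22^{i/4-q/2-1}\ge2^{i/4}.$$
Since $l>j$, the level is not strong, and $m_l\le2K_1d_l$. Hence
$$\min\big(m_l^2/d_l,\sqrt{m_ld_l}\big)\ge cz^2,\qquad\min(d_l,t_l)\ge c\mu_l. \tag{13}$$

Next we bound $h_l(m_l)$ from below when $x_j\ge\eta2^j$.

- If $j$ is a parent of $l$, then $a_{jl}\ge\kappa2^{-q-i}$ and $m_l^2\le2^q4^jz^2$. By (6), $h_l(m_l)\ge c2^{-i}z^{-2}$.
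- Otherwise $j\le2(q+i)$, so that $l\le5q+4i$. Then $h_l(m_l)\ge2a_l/(1+m_l^2)\ge\kappa4^{-l}z^{-2}\ge c2^{-8i}z^{-2}$.

As $2^i\le z^4$, both cases give $h_l(m_l)\ge cz^{-34}$. The event $\{x_j\ge\eta2^j\}$ is determined by $x_{<l}$, so Lemma 1a) and (13) give
$$\Pi\big(x_l\le t_l,\ x_j\ge\eta2^j\mid Y\big)\le Cz^{35}e^{-cz^2}\le\frac Cz\le\frac{C'}{K_22^{i/4}}.$$
Fix $K_2$ so that the sum over $i$ is at most $\delta$. By (12) and (13), with posterior probability at least $1-2\delta$,
$$\sum_ld_lw_l\ge\frac12\sum_l\min(d_l,x_l)\ge c\Big(2^j+\sum_{l\text{ relevant}}\mu_l\Big)\ge c'\,nR_n(f).$$
The left side is the trace of the covariance of $\sqrt n\,\theta$ given $x$ and $Y$. Proposition 3 in the Appendix now yields (ii). ∎

### 3.1. Proof of Lemma 1

Given $x_{<l}$, the posterior of $x_l$ is proportional to $\lambda_lZ_l\,dF_l$, where
$$Z_l(t)=E\Big[\prod_{i>l}\lambda_i(x_i)\ \Big|\ x_{<l},\ x_l=t\Big]$$
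is an expectation under the prior. We first show that raising $x_l$ cannot reduce $Z_l$ by much:
$$Z_l(t)\ge c\,(1+t/\sqrt{d_l})^{-1}Z_l(s),\qquad0<s\le t. \tag{14}$$

Draw the whole sequence $x$ from the prior, continuing from $(x_{<l},s)$. Construct a second sequence $x'\ge x$, starting from $(x_{<l},t)$, as follows. For $i=l+1,l+2,\dots$ set $x_i'=\max(x_i,\xi_i)$. Here $\xi_i$, given $x$ and the earlier $\xi$'s, has distribution function
$$H_i(u)=\prod_j\Big(\frac{u^2+x_j^2}{u^2+(x_j')^2}\Big)^{a_{ji}},\qquad u\ge0.$$
This is a distribution function because $x_j'\ge x_j$. Moreover $F_i(\cdot\mid x_{<i})H_i=F_i(\cdot\mid x'_{<i})$. So $x'$ has the law of the prior continued from $(x_{<l},t)$.

Let $b_i=2^{i/3}$, and suppose that $\xi_j\le b_j$ for $l<j<i$. For each such $j$, either $x_j'=x_j$ or $x_j'\le b_j$. A parent $j$ of $i$ satisfies $b_i^2\ge2^j$ and $b_j^2/b_i^2\le2^{-j/3}$. Hence
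$$H_i(b_i)\ge(1+t^2/d_l)^{-a_{li}}\prod_{j>l}(1+2^{-j/3})^{-a_{ji}}.$$
Multiply over $i$ and use $\sum_ia_{ji}\le3\kappa<1/2$. For every $x$, the event $\{\xi_i\le b_i\text{ for all }i>l\}$ then has conditional probability at least $c(1+t/\sqrt{d_l})^{-1}$.

By (10), $m_i^-\le\Lambda(1+i)^{1/4}2^{i/2}$. So on the event just described, (8) gives
$$\sum_{i>l}\log\frac{\lambda_i(x_i')}{\lambda_i(x_i)}\ge-\sum_{i\ge0}\Big(\Lambda(1+i)^{1/4}2^{-i/6}+2^{-i/3}\Big)\ge-C.$$
Taking expectations proves (14).

Now let $0<s\le s_1<s_2$. The $F_l$-measure of $[s_1,s_2]$ is at least $F_l(s_1)h_l(s_2)\log(s_2/s_1)$. Comparing the posterior masses of $(0,s]$ and $[s_1,s_2]$ by means of (14), we obtain
$$\Pi(x_l\le s\mid x_{<l},Y)\le C\,\frac{1+s_2/\sqrt{d_l}}{h_l(s_2)\log(s_2/s_1)}\cdot\frac{F_l(s)}{F_l(s_1)}\cdot\frac{\sup_{[0,s]}\lambda_l}{\inf_{[s_1,s_2]}\lambda_l}. \tag{15}$$

For a), take $(s,s_1,s_2)=(t_l,2t_l,3t_l)$. The function $\lambda_l$ increases on $[0,m_l]$, which contains $[0,3t_l]$. By (7),
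$$\log\frac{\lambda_l(2t_l)}{\lambda_l(t_l)}\ge\frac{t_ld_lm_l}{4(d_l+2t_l)^2}\ge\frac1{36}\min\Big(\frac{m_l^2}{d_l},\sqrt{m_ld_l}\Big).$$
In the last step we used $d_l+2t_l\le\frac32\max(d_l,\sqrt{m_ld_l})$.

For b), take $l=0$ and $(s,s_1,s_2)=(\eta,1/2,1)$. The last factor in (15) is at most $e$, by (8) and $m_0^-\le1$. Finally $h_0(1)\ge\kappa$ and $F_0(\eta)/F_0(1/2)\le(5\eta^2)^\kappa$. ∎

### 3.2. Proof of Lemma 2

We use the following one-dimensional fact. Let $T>0$ be a random variable such that $\log T$ has density $p(u)\propto\lambda_l(e^u)\varphi(u)$. Suppose $(\log\varphi)'\le\beta$ with $1\le\beta\le d_l/48$, and put $\tau=2m_l^++\sqrt{48\beta d_l}$. For $t\ge\tau$, (7) gives
$$t(\log\lambda_l)'(t)\le-\tfrac1{16}\min(t^2/d_l,d_l)\le-3\beta.$$
Consequently
$$(\log p)'\le-2\beta\ \text{ on }[\log\tau,\infty),\qquad\Pr(T>s\tau)\le s^{-2\beta}\ \ (s\ge1),\qquad ET\le2\tau. \tag{16}$$

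**Step 1: a rough bound at every level.** Let $l>J$, and condition on $Y$ and on all $x_i$ with $i\ne l$. Then $u=\log x_l$ has a density of the above form, with
$$\varphi(u)=h_l(e^u)F_l(e^u)\prod_{i\text{ child of }l}h_i(x_i)F_i(x_i).$$
The factors $h_l(e^u)$ and $F_i(x_i)$ decrease in $u$. The logarithmic derivative of $F_l(e^u)$ is at most $1$. By (6), that of each $h_i(x_i)$ is at most $2$. We may therefore take $\beta=2l+3$, which is at most $d_l/48$ since $l\ge11$.

By (16), (10) and a union bound, there is a $C_0=C_0(\Lambda,\delta)$ such that
$$G=\big\{x_l\le C_0\big(\mu_l+\sqrt{l\,d_l}\big)\text{ for all }l>J\big\}$$
has posterior probability at least $1-\delta/2$. The remaining steps remove the factor $\sqrt l$ and control the sum over high levels.

**Step 2: a reference measure.** Put $J'=3J/2$. Condition on $x_0,\dots,x_{J'}$, and assume that these satisfy the constraints in $G$. By (9),
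$$\sum_{J<l\le J'}x_l\le Cr. \tag{17}$$

For $l>J'$ we factor $F_l=F_l^0F_l^1$ as follows.

- If $l\le2J$, all parents of $l$ are below $J'$. We take $F_l^0=F_l$ and $F_l^1=1$.
- If $l>2J$, we let $F_l^1$ be the product of the factors of $F_l$ that belong to parents $j>J$, and $F_l^0$ the product of the others.

In both cases $F_l^0$ is fixed by the conditioning. Under the conditional prior we may thus write $x_l=\max(A_l,\xi_l)$. The $A_l$ are independent with laws $F_l^0$. Given $A$ and the earlier $\xi$'s, the variable $\xi_l$ has law $F_l^1$. In particular $\xi_l=0$ for $l\le2J$.

Define a probability measure $\nu$ by making the $A_l$ independent with laws proportional to $\lambda_l\,dF_l^0$, and leaving the law of $\xi$ given $A$ unchanged. The conditional posterior of $(A,\xi)$ then has $\nu$-density $\Psi/E_\nu\Psi$, where
$$\Psi=\prod_{l>2J}\Psi_l,\qquad\Psi_l=\lambda_l(x_l)/\lambda_l(A_l).$$
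The infinite product of the $\lambda_l(A_l)$ causes no difficulty here. For large $l$, the prior mean of $A_l$ is at most $\pi na_l$, and $\lambda_l(t)\le1+te^{C\sqrt l}$ by (8). So $\prod_l\max(1,\lambda_l(A_l))$ is integrable under the prior, and dominated convergence applies.

We claim that $X=\sum_{l>J}x_l$ satisfies
$$E_\nu X\le Cr. \tag{18}$$
For $J'<l\le2J$, (16) with $\beta=1$ and (10) give
$$E_\nu A_l\le C\big(\mu_l+(1+2J-l)^{1/4}\sqrt{d_l}\big).$$
These bounds sum to at most $Cr$.

Now let $l=2J+i$ with $i\ge1$, so that $\sqrt{d_l}=r2^{i/2}$. By (9) and (10),
$$|m_l|\le Ci^{1/4}\sqrt{d_l}. \tag{19}$$
The analogue $h_l^0$ of (6) for $F_l^0$ satisfies
$$h_l^0\le2a_l+2\sum_{j\le J}a_{jl}\le2^{-i}.$$
Let $\tau\le Ci^{1/4}\sqrt{d_l}$ be as in (16) with $\beta=1$. By (8), $|\log\lambda_l|\le C\sqrt i$ on $[0,\tau]$. The $\nu$-density $p$ of $\log A_l$ therefore satisfies
$$p(\log t)=\frac{\lambda_l(t)h_l^0(t)F_l^0(t)}{\int\lambda_l\,dF_l^0}\le2^{-i}e^{C\sqrt i},\qquad t\le\tau.$$
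For $t>\tau$, (16) gives $p(\log t)\le p(\log\tau)(\tau/t)^2$. Hence
$$E_\nu A_l=\int_0^\infty p(\log t)\,dt\le2\tau2^{-i}e^{C\sqrt i}\le r2^{-i/2}e^{C'\sqrt i},$$
and these bounds also sum to at most $Cr$.

Finally, as in Section 2.2,
$$E_\nu(\xi_l\mid A,\xi_{<l})\le\pi\sum_{j>J}a_{jl}x_j. \tag{20}$$
Let $X_N=\sum_{J<l\le N}x_l$, which has finite mean by induction on $N$. Since $x_l\le A_l+\xi_l$ and $3\pi\kappa<1/2$, (17), (20) and the bounds on $E_\nu A_l$ give $E_\nu X_N\le Cr+\frac12E_\nu X_N$. Letting $N\to\infty$ proves (18).

**Step 3: comparison with the posterior.** For $l>2J$ we have $d_l\ge r^2$ and, by (19), $|m_l|/d_l\le C/r$. So (8) gives
$$\log\Psi\ge-CX/r-(X/r)^2.$$
By (18) and Markov's inequality, $E_\nu\Psi\ge c$.

For an upper bound, combine (8), (19) and the inequality $e^y\le1+ye^y$. For $l=2J+i$ this gives
$$\Psi_l^2\le1+\frac{m_l^+\xi_l}{d_l}\exp\frac{(m_l^+)^2}{2d_l}\le1+\frac{\xi_l}{\sqrt{d_l}}\,e^{C\sqrt i}.$$
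Suppose the constraints in $G$ hold below level $l$. Every parent $j>J$ of $l$ has $j\le2l/3$, and hence
$$x_j\le C_0\big(r+\sqrt l\,2^{l/3}\big)\le C2^{-i/10}\sqrt{d_l}.$$
In that case (20) shows that $E_\nu(\Psi_l^2\mid A,\xi_{<l})\le1+2^{-i/10}e^{C\sqrt i}$. Successive conditioning and Fatou's lemma give
$$E_\nu(\Psi^21_G)\le\prod_{i\ge1}\big(1+2^{-i/10}e^{C\sqrt i}\big)<\infty.$$
By the Cauchy–Schwarz inequality and (18), for every $t>0$,
$$\Pi\big(G\cap\{X>tr\}\mid x_0,\dots,x_{J'},Y\big)\le C\,\nu(X>tr)^{1/2}\le C't^{-1/2}.$$
The left side vanishes if $x_0,\dots,x_{J'}$ violate the constraints in $G$. Integrate over these variables, choose $t$ with $C't^{-1/2}\le\delta/2$, and add the posterior probability of $G^c$. ∎

## 4. Proof of Theorem 3

We may assume $\alpha<1$. Put $\delta=\alpha/3$. By (1) there are $K$ and $n_1\ge n_0$ such that
$$\sup_{f_0\in\ell^2}\Pr\nolimits_{f_0}\big(|C_n|^2>KR_n(f_0)\big)\le\delta,\qquad n\ge n_1. \tag{21}$$
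Below, $L$ is taken large in terms of $\delta$, $K$, $n_1$ and $B$ only.

Let $\|f\|\le B$ and $f\notin\mathcal Q(L)$. There is an $N$ with
$$\tau:=\sum_{k\ge N}f_k^2>L\sum_{N\le k<LN^2}f_k^2 .$$
Let $D$ be the power of two in $(LN^2/2,LN^2]$. Split $f=f'+f''$, where $f'_k=f_k1\{k<D\}$. Then $\tau/2\le\|f''\|^2\le\tau$. Set
$$n=\lfloor\delta\sqrt D/\tau\rfloor.$$
Since $\sqrt D/\tau\ge\sqrt{L/2}/B^2$, for large $L$ we have $n\ge n_1$ and $n\ge\delta\sqrt D/(2\tau)$.

Let $U$ have law $dU$. Then $f_0=Uf'$ and $V=Uf''$ are independent, and we condition on $f_0$. Using the power of two in $[N,2N)$ in the definition of $R_n$, we find for large $L$ that
$$KR_n(f_0)\le K\Big(\frac{2N}n+\frac\tau L\Big)\le K\tau\Big(\frac6{\delta\sqrt L}+\frac1L\Big)\le\frac{\|f''\|^2}4 .$$
By (21), the event $S=\{|C_n|\le\|f''\|/2\}$ therefore has $\Pr_{f_0}(S^c)\le\delta$.

We first show that $S$ remains likely when $V$ is added. By Propositions 1 and 2, the $\chi^2$-divergence of the mixture $E_V\Pr_{f_0+V}$ from $\Pr_{f_0}$ is at most
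$$\exp\{n^2\tau^2/(2D)\}-1\le e^{\delta^2/2}-1\le\delta^2.$$
Hence
$$E_V\Pr\nolimits_{f_0+V}(S^c)\le2\delta. \tag{22}$$

Next we show that a set this small rarely contains $f_0+V$. For $a\in\ell^2$, the inequality $\|V-a\|\le\|f''\|/2$ forces $a\ne0$ and
$$2\langle V,a\rangle\ge\tfrac34\|f''\|^2+\|a\|^2\ge\sqrt3\,\|f''\|\,\|a\|.$$
By Proposition 2 and Chernoff's bound, this has probability at most $e^{-3D/8}$.

For fixed $Y\in S$, the set $C_n-f_0$ lies in a ball of radius $\|f''\|/2$. Fubini's theorem thus gives
$$E_V\Pr\nolimits_{f_0}(S,\ f_0+V\in C_n)\le e^{-3D/8}.$$
For each fixed $V$, the likelihood ratio $d\Pr_{f_0+V}/d\Pr_{f_0}$ has second moment $e^{n\|f''\|^2}\le e^{\sqrt D}$. By the Cauchy–Schwarz inequality, for large $L$,
$$E_V\Pr\nolimits_{f_0+V}(S,\ f_0+V\in C_n)\le e^{\sqrt D/2-3D/16}\le\delta.$$
Adding (22) and integrating over $f_0$ proves (4).

If $f\notin\mathcal Q$, the first assertion provides a sequence $n_i\to\infty$ along which the integral in (4) tends to zero. Fatou's lemma gives the last assertion. ∎

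## 5. Proof of Theorem 4

Fix $\delta\in(0,1/2)$ and take $K$ from (5). The blocks are independent under the posterior, and the posterior of block $l$ depends only on $(y_k:k\in I_l)$. Put
$$p_l=\Pi_n\Big(\sum_{k\in I_l}\theta_k^2>K/n\ \Big|\ Y\Big).$$
Since $R_n(0)=1/n$, independence and (5) give $\prod_l(1-E_0p_l)\ge1/2$. Hence $\sum_lE_0p_l\le\log2$. We can therefore choose integers $j=j_n\in[\frac18\log_2n,\frac14\log_2n]$ with $E_0p_{2j}\to0$.

Fix $T>2K(3+2M)^2$. Let $f'_k=k^{-1}1\{k<2^j\}$, so that $R_n(f')\le2^j/n$. Let $V$ be uniform on the sphere of squared radius $T2^j/n$ in block $2j$, and put $f=f'+V$.

For large $n$ we have $\|V\|^2\le2^{-j}$, and then $\|f\|\le2$. Moreover $f\in\mathcal Q(12)$, as two cases show.

- If $2N\le2^j$, the energy beyond $N$ is at most $3/N$, while the energy in $[N,2N)$ is at least $1/(4N)$.
- If $2N>2^j$, then $f_k=0$ for all $k\ge12N^2$.

Outside block $2j$, the data have the same law under $f$ and $f'$. Inside it, Propositions 1 and 2 give
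$$E_VE_f\,p_{2j}\le\big(e^{T^2/2}E_0p_{2j}\big)^{1/2}\to0.$$
Put $\rho^2=2K2^j/n$. Applying (5) at $f'$ to the coordinates outside block $2j$, we obtain
$$E_VE_f\,\Pi_n(\|\theta-f'\|>\rho\mid Y)\le\delta+o(1).$$
The same bound then holds for some fixed value of $V$.

Let $\gamma'=\min(\gamma,1-\gamma)$. With $\Pr_f$-probability at least $1-\delta/\gamma'-o(1)$, the ball of radius $\rho$ around $f'$ has posterior mass greater than $1-\gamma'$. On that event $\hat r_n\le2\rho$ and $\|\hat\theta_n-f'\|\le3\rho$. So $C_n(M)$ lies within distance $(3+2M)\rho$ of $f'$. By the choice of $T$, it does not contain $f$. Since $\delta$ was arbitrary, the theorem follows. ∎

## Appendix

The following standard facts were used above.

**Proposition 1** (see [8]). *Let $f_0\in\ell^2$, and let $V,V'$ be independent copies of a bounded random element of $\ell^2$. The density $Z$ of the mixture $E_V\Pr_{f_0+V}$ with respect to $\Pr_{f_0}$ satisfies $E_{f_0}Z^2=Ee^{n\langle V,V'\rangle}$. Moreover, for every statistic $0\le\phi\le1$,*
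$$|E_{f_0}(Z-1)\phi|\le(E_{f_0}Z^2-1)^{1/2},\qquad E_{f_0}Z\phi\le(E_{f_0}Z^2\cdot E_{f_0}\phi)^{1/2}.$$

This follows from the Gaussian likelihood ratio formula and the Cauchy–Schwarz inequality.

**Proposition 2.** *Let $D$ be a power of two, and let $f\in\ell^2$ vanish for $k<D$. Then, for all $a\in\ell^2$,*
$$\int e^{\langle a,Uf\rangle}\,dU\le\exp\{\|a\|^2\|f\|^2/(2D)\}.$$

*Proof.* A coordinate of a uniform unit vector in $\mathbb R^d$ is symmetric, and its even moments are at most those of $N(0,1/d)$. Apply this in each block, and use the independence of the blocks and $d_l\ge D$. ∎

**Proposition 3.** *Let $X_k$ be independent normal variables with arbitrary means and with variances $\sigma_k^2$, where $0<\sigma^2=\sum_k\sigma_k^2<\infty$. Then $\Pr(\sum_kX_k^2\le\eta\sigma^2)\le\sqrt{e\eta}$ for every $\eta>0$.*

*Proof.* For $u>0$ we have $Ee^{-uX_k^2}\le(1+2u\sigma_k^2)^{-1/2}$. The probability is therefore at most $e^{u\eta\sigma^2}(1+2u\sigma^2)^{-1/2}$. Take $u=1/(2\eta\sigma^2)$. ∎
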